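# Null controllability of the heat equation below Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\rho(x)\partial_t y-\operatorname{div}(A(x)\nabla y)=\mathbf 1_{\mathcal O}f$ is null controllable, in any time and from any open set, for every measurable density $\rho$ bounded above and below. This holds in all dimensions if $A$ is Lipschitz, and in the plane if $A$ is only Dini continuous. The cost depends on $\rho$ only through its bounds. This settles the problem of uniform null controllability with a rapidly oscillating density in several dimensions. For Lipschitz $A$ the cost is at most $\exp(C/T^2)$, and the exponent $2$ is optimal in dimensions $d\ge3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a smooth bounded connected domain, and let $\mathcal O\subset\Omega$ be nonempty and open. Let $A(x)$ be real symmetric and $\rho(x)$ measurable, with
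$$\Lambda^{-1}I\le A\le\Lambda I,\qquad \Lambda^{-1}\le\rho\le\Lambda .$$
Put $L=\operatorname{div}(A\nabla\,\cdot)$ and consider
$$\rho\,\partial_ty-Ly=\mathbf 1_{\mathcal O}f,\qquad y|_{\partial\Omega}=0,\qquad y(0)=y_0. \tag{1}$$

Write $\|\cdot\|$ and $\|\cdot\|_{\mathcal O}$ for the norms of $L^2(\Omega,\rho\,dx)$ and $L^2(\mathcal O,\rho\,dx)$. The Dirichlet operator $\mathcal L=-\rho^{-1}L$ is positive and self-adjoint in the first space. Let $K(T)\in(0,\infty]$ be the least constant such that
$$\|u(T)\|^2\le K(T)^2\int_0^T\|u(t)\|_{\mathcal O}^2\,dt\qquad\text{for all }u(t)=e^{-t\mathcal L}u_0 .$$
By duality, $K(T)<\infty$ if and only if every $y_0\in L^2$ can be driven to $y(T)=0$. The control can then be chosen with $\|f\|_{L^2}\le C(\Lambda)K(T)\|y_0\|$.

### Previous results

* **Lipschitz coefficients.** Null controllability is due to Lebeau–Robbiano [15] and Fursikov–Imanuvilov [11]. It holds with $K(T)\le e^{C/T}$ for Lipschitz coefficients [12, 14]. The recent work [24] treats unbounded potentials, still with a Lipschitz principal part.
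* **Interfaces.** Coefficients that are regular away from smooth interfaces are treated in [7, 16].
* **One dimension.** Alessandrini–Escauriaza [2] allow bounded measurable $A$ and $\rho$.
* **Oscillating densities.** López–Zuazua [17] proved in one dimension that the cost is bounded uniformly in $\varepsilon$ for a $C^2$ periodic density $\rho(x/\varepsilon)$. In several dimensions, Tebou [22] obtained uniform null controllability after adding an extra control that vanishes as $\varepsilon\to0$.
* **An obstruction.** For $d\ge3$, Filonov [9] constructed a matrix $A$ lying in every $C^\alpha$, $\alpha<1$, that has a compactly supported eigenfunction. Null controllability then fails.

To my knowledge, for $d\ge2$ the question was open for general non-Lipschitz densities, as was uniformity in $\varepsilon$ without an extra control. It was also open for Hölder continuous $A$ in the plane. See [23] for background on these problems.

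### New results

**Theorem 1.** *Let $A$ be Lipschitz. There is $C=C(\Omega,\mathcal O,A,\Lambda)$ such that, for every measurable $\rho$ with $\Lambda^{-1}\le\rho\le\Lambda$,*
$$K(T)\le\exp(C/T^2),\qquad 0<T\le1 .$$

In particular, $\rho(x/\varepsilon)\partial_ty-\Delta y=\mathbf 1_{\mathcal O}f$ is null controllable with controls bounded independently of $\varepsilon$, in every dimension and every time. Neither periodicity nor regularity of $\rho$ is needed.

Call $\omega$ an *admissible modulus* if it is concave and nondecreasing, $\omega(r)\ge\sqrt r$ on $[0,1]$, and
$$\omega_*(r):=\int_0^r\omega(s)\,\frac{ds}s<\infty .$$
Every Dini continuous function on $\overline\Omega$ has an admissible modulus of continuity.

**Theorem 2.** *Let $d=2$ and let $A$ have an admissible modulus $\omega$. Then (1) is null controllable in every time $T>0$, for every measurable $\rho$ with $\Lambda^{-1}\le\rho\le\Lambda$. More precisely, there is $C$, independent of $\rho$, such that*
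$$K(T)\le e^{C\tau}\qquad\text{whenever }\tau\ge C\text{ and }C\omega_*(1/\tau)\le T\le1. \tag{2}$$
*If $A\in C^\alpha(\overline\Omega)$ with $0<\alpha<1$, then $K(T)\le\exp(CT^{-\max(2,1/\alpha)})$.*

By [9], Theorem 2 is false for $d\ge3$. The case of merely measurable $A$ in the plane is not settled here.

**Theorem 3.** *Let $d\ge3$ and $\Omega\setminus\overline{\mathcal O}\ne\emptyset$. There are a smooth $A$ and constants $\Lambda,c>0$ such that $\sup_\rho K(T)\ge\exp(c/T^2)$ for all small $T$, the supremum being over $\Lambda^{-1}\le\rho\le\Lambda$. Moreover, there is one such $\rho$ with*
$$\limsup_{T\to0}\frac{\log\log K(T)}{\log(1/T)}=2 .$$

Thus the classical cost $e^{C/T}$ fails for measurable densities.

### Method

Our treatment of the time variable resembles the strategy of Baudouin, Ervedoza and Osses [4, §3], which builds on [21]. They transform the time variable to obtain an elliptic problem and apply a single elliptic Carleman estimate. They choose the Carleman parameter proportional to the parameter of the transform, and keep what cannot be absorbed as an explicit remainder.

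Their Fourier–Bros–Iagolnitzer transform would leave $\rho$ in the principal part. We use instead the first $N$ Taylor coefficients in time. These solve an elliptic system in which $\rho$ appears only in a zeroth-order coupling of size $N/T$, with a remainder of size $2^{-N}$. We take $N$ proportional to the Carleman parameter $\tau$, so the coupling is absorbed by any estimate that gains more than one power of $\tau$.

For Lipschitz $A$ the classical gain $\tau^{3/2}$ suffices. For Dini $A$ in the plane we prove a new estimate with gain $\tau/\omega(1/\tau)$. It must hold for systems of arbitrary size, so the scalar planar theory (see [1]) does not apply.

The telescoping argument in Section 2 is due to Miller [19]. For other uses of time analyticity in observability, see [3].

Constants $C,c$ never depend on $\rho$, $\tau$, the solution, or its number of components $N$. For vectors, $|\cdot|$ is the Euclidean norm.

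## 2. From an elliptic inequality to observability

For an admissible $\omega$, consider the following property of $(\Omega,\mathcal O,A)$. It does not involve $\rho$.

**Property $(E_\omega)$.** *There is $C_0\ge1$ such that for all $N\ge1$, $\tau\ge C_0$, $\kappa\ge0$ and $U\in (H^1_0\cap L^\infty)(\Omega;\mathbb R^N)$,*
$$|LU|\le\frac{\tau}{C_0\,\omega(1/\tau)}\,(|U|+\kappa)\ \text{ a.e.}\quad\Longrightarrow\quad\|U\|_{L^2(\Omega)}\le e^{C_0\tau}\big(\|U\|_{L^2(\mathcal O)}+\kappa\big).$$

**Proposition 4.** *Property $(E_\omega)$ implies (2), in any dimension.*

*Proof.* **Step 1.** We show that there are $C_1,C_2\ge1$ such that
$$\|u(t)\|^2\le e^{C_2\tau}\int_0^t\|u(s)\|_{\mathcal O}^2\,ds+e^{-\tau}\|u(0)\|^2 \tag{3}$$
whenever $\tau\ge C_2$ and $C_1\omega(1/\tau)\le t\le1$. Note that then $t\ge\tau^{-1/2}$.

We may assume that $u_0$ is real and $\|u_0\|=1$. The function $u(z)=e^{-z\mathcal L}u_0$ is holomorphic for $\operatorname{Re}z>0$, and
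$$\|u(z)\|\le1,\qquad\|u(z)\|_{L^\infty}\le C(\operatorname{Re}z)^{-d/4}.$$
The second bound is Nash's estimate [5, §2.4], combined with the unitarity of $e^{-is\mathcal L}$. Its constant depends only on $d$ and $\Lambda$.

Put $I=\int_0^t\|u\|_{\mathcal O}^2$ and $m=\max_{[t/2,t]}\|u\|_{\mathcal O}\le1$. On $[t/2,t]$ we have $\|u'\|\le1/t$. Hence $\|u\|_{\mathcal O}\ge m/2$ on an interval of length $mt/4$, which gives $m^3\le16I/t$.

Apply the two-constants theorem to the subharmonic function $\log\|u(z)\|_{\mathcal O}$ in the half-plane slit along $[t/2,t]$. It gives an absolute $\vartheta\in(0,1)$ such that
$$\|u(z)\|_{\mathcal O}\le m^\vartheta\qquad\text{for }|z-t|\le t/2 .$$

Define $a_k=(t/4)^k\,u^{(k)}(t)/k!\in H_0^1(\Omega)$. Cauchy's estimates and the equation give
$$\|a_k\|_{\mathcal O}\le2^{-k}m^\vartheta,\qquad\|a_k\|_{L^\infty}\le C2^{-k}t^{-d/4},\qquad La_k=\frac{4(k+1)}t\,\rho\,a_{k+1}.$$
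So $U=(a_0,\dots,a_{N-1})$ satisfies
$$|LU|\le\frac{4\Lambda N}{t}\,(|U|+\kappa),\qquad\kappa=\|a_N\|_{L^\infty}.$$

Take $N=\lceil(C_0+2)\tau/\log2\rceil$. If $C_1$ is large, then $4\Lambda N/t\le\tau/(C_0\omega(1/\tau))$. Since $a_0=u(t)$, property $(E_\omega)$ yields
$$\|u(t)\|\le Ce^{C_0\tau}m^\vartheta+C\tau^{d/8}e^{-2\tau}.$$
For large $\tau$ it follows that $\|u(t)\|^2\le e^{C\tau}I^{2\vartheta/3}+\frac12e^{-\tau}$. Young's inequality gives (3).

**Step 2.** Let $q=1+1/C_2$. For $j\ge1$ put
$$\tau_j=q^j\tau,\qquad T_j=C_1\sum_{i\ge j}\omega(1/\tau_i).$$
By monotonicity of $\omega$, we have $T_1\le C_1\omega_*(1/\tau)/\log q$. This is at most $T$ under the condition in (2), if $C$ is large.

Apply (3) on $(T_{j+1},T_j)$ with parameter $\tau_j$. Since $C_2\tau_{j+1}=(C_2+1)\tau_j$, we get
$$e^{-C_2\tau_j}\|u(T_j)\|^2-e^{-C_2\tau_{j+1}}\|u(T_{j+1})\|^2\le\int_{T_{j+1}}^{T_j}\|u\|_{\mathcal O}^2 .$$
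Summing over $j$ gives $\|u(T)\|^2\le\|u(T_1)\|^2\le e^{C_2\tau_1}\int_0^T\|u\|_{\mathcal O}^2$. ∎

## 3. Proof of Theorem 1

We use the stationary form of the Fursikov–Imanuvilov Carleman estimate [11]; see [12] and the appendix of [14] for Lipschitz coefficients.

*If $A$ is Lipschitz, there are $\varphi\in C^2(\overline\Omega)$ and $C$ such that, for all $\tau\ge C$ and $v\in H^2\cap H^1_0(\Omega)$,*
$$\tau^3\int_\Omega e^{2\tau\varphi}v^2\le C\int_\Omega e^{2\tau\varphi}|Lv|^2+C\tau^3\int_{\mathcal O}e^{2\tau\varphi}v^2 .$$

Let $\omega(r)=\sqrt r$ and let $U$ satisfy the hypothesis of $(E_\omega)$. Its components lie in $H^2$ by elliptic regularity. Summing the Carleman estimate over the components gives
$$\int_\Omega e^{2\tau\varphi}|U|^2\le\frac{2C}{C_0^2}\int_\Omega e^{2\tau\varphi}(|U|^2+\kappa^2)+C\int_{\mathcal O}e^{2\tau\varphi}|U|^2 .$$
For large $C_0$ the first term in $|U|^2$ is absorbed, and $(E_\omega)$ follows. Since $\omega_*(r)=2\sqrt r$, Proposition 4 with $\tau$ a large multiple of $T^{-2}$ proves Theorem 1. ∎

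## 4. Proof of Theorem 2

Throughout this section $d=2$. We prove $(E_\omega)$.

### 4.1. Two tools

We use the interior gradient estimate for Dini coefficients [6, Theorem 1.5 and its proof].

*Let $A$ have modulus $C\omega$ on a disc $D=D(z,r)$ with $r\le1$. Let $v\in H^1(D)$ solve $Lv=\operatorname{div}g$, where $g$ has a concave Dini modulus $\omega_g$. Then $v\in C^1(D)$ and*
$$|\nabla v(z)|\le C\Big(r^{-1}\|\nabla v\|_{L^2(D)}+\int_0^r\omega_g(s)\,\frac{ds}s\Big). \tag{4}$$

If $Lv$ is bounded, take for $g$ the gradient of its Newtonian potential and use Caccioppoli's inequality. This gives
$$|\nabla v(z)|\le C\big(r^{-1}\|v\|_{L^\infty(D)}+r\|Lv\|_{L^\infty(D)}\big). \tag{5}$$
By applying (5) to $\langle e,U\rangle$ for unit vectors $e$, we see that it holds for $\mathbb R^N$-valued $U$, with $C$ independent of $N$.

The second tool is a moving-frame identity. Coordinates in the plane are $(x,y)$.

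**Lemma 5.** *Let $P,Q$ be locally Lipschitz maps from a planar open set to a Euclidean space, linearly independent at each point. Write the polar decomposition $(P\ Q)=(e_1\ e_2)S$, where $e_1,e_2$ are orthonormal and $S$ is a positive symmetric $2\times2$ matrix. Let $n=\operatorname{tr}S$, and let $\Pi$ be the orthogonal projection onto $\{P,Q\}^\perp$. Then, in distributions,*
$$\Delta\log n=\operatorname{div}B+\frac{\langle\Pi P_x,\Pi Q_y\rangle-\langle\Pi P_y,\Pi Q_x\rangle}{\det S},$$
*where $|B|\le2(|P_x-Q_y|+|P_y+Q_x|)/n$.*

*Proof.* The frame $e_1,e_2$ is locally Lipschitz. For $j\in\{x,y\}$ put $\gamma_j=\langle e_1,\partial_je_2\rangle=-\langle\partial_je_1,e_2\rangle$. Differentiating the identities $n=\langle P,e_1\rangle+\langle Q,e_2\rangle$ and $\langle P,e_2\rangle=\langle Q,e_1\rangle$ gives
$$\partial_jn=\langle P_j,e_1\rangle+\langle Q_j,e_2\rangle,\qquad n\gamma_j=\langle Q_j,e_1\rangle-\langle P_j,e_2\rangle .$$
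Define $B=(\partial_x\log n-\gamma_y,\ \partial_y\log n+\gamma_x)$. Then
$$nB_1=\langle P_x-Q_y,e_1\rangle+\langle P_y+Q_x,e_2\rangle,\qquad nB_2=\langle P_y+Q_x,e_1\rangle-\langle P_x-Q_y,e_2\rangle,$$
which gives the bound on $B$. Moreover,
$$\Delta\log n-\operatorname{div}B=\partial_x\gamma_y-\partial_y\gamma_x=\langle\partial_xe_1,\partial_ye_2\rangle-\langle\partial_ye_1,\partial_xe_2\rangle .$$
The last equality holds for Lipschitz maps by mollification.

The components of $\partial_ie_1$ and $\partial_je_2$ in $\operatorname{span}(P,Q)$ are multiples of $e_2$ and $e_1$ respectively, so they are orthogonal. The right side therefore equals $J(e_1,e_2)$, where
$$J(a,b)=\langle\Pi a_x,\Pi b_y\rangle-\langle\Pi a_y,\Pi b_x\rangle.$$
Finally, $J$ is antisymmetric and $(\Pi P_j\ \ \Pi Q_j)=(\Pi\partial_je_1\ \ \Pi\partial_je_2)S$. Hence $J(P,Q)=\det S\cdot J(e_1,e_2)$. ∎

### 4.2. A Carleman estimate with a solution-dependent weight

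Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. On the cylinder $\mathbb R\times\mathbb T$ put $Z=[-1,11]\times\mathbb T$ and $\varphi(x)=(x-12)^2$.

**Proposition 6.** *Let $\sigma:\mathbb R\times\mathbb T\to[\Lambda^{-1},\Lambda]$ have modulus $H\omega$. There is $C=C(\Lambda,H,\omega)$ with the following property. Let $\tau\ge C$, and let $U\in C^1(\mathbb R\times\mathbb T;\mathbb R^N)$ vanish outside $[0,10]\times\mathbb T$, with $f=\operatorname{div}(\sigma\nabla U)$ bounded. Then there is a continuous function $\theta$ with*
$$|\theta(z)-\theta(z')|\le1+\tau\operatorname{dist}(z,z') \tag{6}$$
*such that $\psi=\tau\varphi-\theta$ satisfies*
$$\|e^\psi U\|_{L^\infty}\le C\,\frac{\omega(1/\tau)}{\tau}\,\|e^\psi f\|_{L^\infty}. \tag{7}$$

*Proof.* Assume $U\not\equiv0$, and put $\delta=\omega(1/\tau)$. Admissibility gives
$$\tau\delta^2\ge1,\qquad\delta\log\tau\le2\omega_*(\tau^{-1/2})\to0\quad(\tau\to\infty). \tag{8}$$
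A small constant $\eta\in(0,1)$ will be fixed in Step 4. Until then, constants do not depend on $\eta$.

**Step 1: a first-order system.** Define
$$V(x,y)=-\int_{-\infty}^x(\sigma U_y)(x',y)\,dx',\qquad X(x,y)=\int_{-\infty}^xf(x',y)\,dx' .$$
Then $V_x=-\sigma U_y$ and $V_y=\sigma U_x-X$. Indeed, the two sides of the second identity have the same $x$-derivative and vanish for $x<0$. In particular $V$ is Lipschitz.

Let $s$ be a mollification of $\sqrt\sigma$ at scale $1/\tau$, and put $\nu=\sigma/s^2$ and $\ell=\log s$. For large $\tau$,
$$|\nu-1|\le C\delta\le\tfrac12,\qquad|\nabla\ell|\le C\tau\delta .$$
Set $p=sU$, $q=V/s$ and $F=(p,q)$. Introduce the linear operators
$$R_1(p,q)=q_x+\nu p_y-\nu\ell_y\,p+\ell_x\,q,\qquad R_2(p,q)=q_y-\nu p_x+\nu\ell_x\,p+\ell_y\,q .$$
The equations for $V$ read
$$R_1(p,q)=0,\qquad R_2(p,q)=-X/s. \tag{9}$$

**Step 2: adding a small rotated copy.** Put
$$\varepsilon=\frac{\eta}{\tau\delta^2}\le1,\qquad P=(p,-\varepsilon q),\qquad Q=(q,\varepsilon p).$$
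These maps take values in $\mathbb R^{2N}$. By Cauchy–Schwarz,
$$|P|^2|Q|^2-\langle P,Q\rangle^2\ge(|p|^2+\varepsilon^2|q|^2)(|q|^2+\varepsilon^2|p|^2)-(1-\varepsilon^2)^2|p|^2|q|^2=\varepsilon^2|F|^4 .$$
Thus Lemma 5 applies on $\{F\ne0\}$, and there
$$\det S\ge\varepsilon|F|^2,\qquad|F|\le n\le2|F| .$$
Extend $n$ continuously by $0$ on $\{F=0\}$.

Let $E_i=R_i(P,Q)=(R_i(p,q),\,\varepsilon R_i(-q,p))$. Substituting for $q_x$ and $q_y$ from (9) gives
$$R_1(-q,p)=(1-\nu^2)p_x+\nu X/s+O(\tau\delta|F|),\qquad R_2(-q,p)=(1-\nu^2)p_y+O(\tau\delta|F|).$$
With $G=|\nabla U|+\tau|F|$, it follows that
$$|E_1|+|E_2|\le C(|X|+\varepsilon\delta G),\qquad|P_x-Q_y|+|P_y+Q_x|\le C(|X|+\delta G).$$

The projection $\Pi$ annihilates the zeroth-order terms of $R_i(P,Q)$, because they are multiples of $P$ and $Q$. Hence
$$\Pi Q_x=-\nu\Pi P_y+\Pi E_1,\qquad\Pi Q_y=\nu\Pi P_x+\Pi E_2 .$$
The numerator in Lemma 5 therefore equals
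$$\nu|\Pi P_x|^2+\nu|\Pi P_y|^2+\langle\Pi P_x,E_2\rangle-\langle\Pi P_y,E_1\rangle\ \ge\ -\tfrac12(|E_1|^2+|E_2|^2).$$
We conclude that, on $\{F\ne0\}$,
$$\Delta\log n\ge\operatorname{div}B-C\,\frac{\varepsilon^{-1}|X|^2+\varepsilon\delta^2G^2}{|F|^2},\qquad|B|\le C\,\frac{|X|+\delta G}{|F|}. \tag{10}$$

**Step 3: the weight.** Let $b=c_0\tau/\log\tau$, where $c_0$ is a small absolute constant. Put $B_0=B$ at the points of $Z$ where $F\ne0$ and $|B|\le b$, and $B_0=0$ elsewhere.

Let $\theta$ be the convolution of $\operatorname{div}B_0$ with the fundamental solution $\frac1{4\pi}\log(\cosh x-\cos y)$. Then $\Delta\theta=\operatorname{div}B_0$. The standard log-Lipschitz bound gives, with $r=\operatorname{dist}(z,z')$,
$$|\theta(z)-\theta(z')|\le Cb\,r\,(1+\log_+(1/r)).$$
Considering $r\ge1/\tau$ and $r<1/\tau$ separately, we obtain (6) if $c_0$ is small.

Since $\varphi'\le-2$ on $Z$, the weight $\psi=\tau\varphi-\theta$ satisfies
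$$\psi(x',y')-\psi(x,y)\ge\tau\big(x-x'-\operatorname{dist}(y,y')\big)-1\qquad(-1\le x'\le x\le11). \tag{11}$$
Also, $\psi$ oscillates by at most $C$ on discs of radius $1/\tau$ centred in $Z$.

**Step 4: the maximum principle.** Let $\mathcal M=\max_Ze^\psi n>0$, attained at $z_0$. We have $n=0$ for $x\le0$. For $x\ge10$, $U$ vanishes and $V$ is independent of $x$, so (11) gives $e^\psi n\le Ce^{-\tau}\mathcal M$ on $\{x=11\}$. Hence $z_0$ is interior to $Z$.

Suppose, for a contradiction, that
$$\|e^\psi f\|_{L^\infty}\le\eta\,\frac\tau\delta\,\mathcal M. \tag{12}$$
Integrating in $x$ and using (11), we get $|X|\le C\eta\delta^{-1}\mathcal Me^{-\psi}$ a.e. in $Z$. We also have $|U|\le C\mathcal Me^{-\psi}$ and $|f|\le\tau^2\mathcal Me^{-\psi}$. So (5), with $r=1/\tau$, gives $|\nabla U|\le C\tau\mathcal Me^{-\psi}$ in $Z$.

In a neighbourhood of $z_0$ we have $\mathcal Me^{-\psi}\le2n\le4|F|$. There,
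$$|X|\le C\eta\delta^{-1}|F|,\qquad G\le C\tau|F| .$$
By (10) and (8), $|B|\le C\tau\delta\le b$ a.e. in this neighbourhood when $\tau$ is large. Thus $B=B_0$ there, and (10) gives
$$\Delta(\log n+\psi)\ge2\tau-C\Big(\frac{\eta^2}{\varepsilon\delta^2}+\varepsilon\delta^2\tau^2\Big)=2\tau-2C\eta\tau .$$

Fix $\eta$ with $2C\eta\le1$. Then the continuous function $\log n+\psi$ has distributional Laplacian at least $\tau$ near its interior maximum $z_0$, which is impossible. So (12) fails. Since $e^\psi|U|\le C\mathcal M$, this proves (7). ∎

### 4.3. A three-disc inequality for systems

**Proposition 7.** *Let $R=e^9$ and $r\le1$. Let $\sigma:D(w,Rr)\to[\Lambda^{-1},\Lambda]$ have modulus $H\omega$. There are $C$ and $\vartheta\in(0,1)$, depending only on $\Lambda,H,\omega$, with the following property. If $\tau\ge C$, $M\le\tau/(C\omega(1/\tau))$, and a bounded $U\in H^1_{\rm loc}(D(w,Rr);\mathbb R^N)$ satisfies $|\operatorname{div}(\sigma\nabla U)|\le M|U|$, then*
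$$\sup_{D(w,2r)}|U|\le e^{C\tau}\Big(\sup_{D(w,r)}|U|\Big)^\vartheta\Big(\sup_{D(w,Rr)}|U|\Big)^{1-\vartheta}.$$

*Proof.* Let $a\le b$ be the two suprema on the right. Use the conformal coordinates $(x,y)\mapsto w+re^{x-2+iy}$, and write $L_\sigma=\operatorname{div}(\sigma\nabla\,\cdot)$ in these coordinates. Then $|L_\sigma U|\le R^2M|U|$ on $\{x<11\}$. The disc $D(w,r)$ corresponds to $\{x<2\}$, and $D(w,2r)$ lies in $\{x<3\}$.

Since $\sigma$ is not differentiable, the cutoff must be adapted to it. On $(0,1)\times\mathbb T$ solve $L_\sigma h=0$ with $h=0$ at $x=0$ and $h=1$ at $x=1$. By the De Giorgi–Nash boundary Hölder estimate, the set $\{1/3\le h\le2/3\}$ stays at distance at least $c$ from the boundary. By (5), $|\nabla h|\le C$ on that set.

Let $\zeta$ be smooth, equal to $0$ below $1/3$ and to $1$ above $2/3$, and put $\chi=\zeta(h)$. Then $\nabla\chi$ and $L_\sigma\chi=\zeta''(h)\sigma|\nabla h|^2$ are bounded by $C$. Make the mirror construction on $(9,10)\times\mathbb T$. Put $\chi=1$ for $1\le x\le9$ and $\chi=0$ for $x\notin(0,10)$.

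We have $L_\sigma(\chi U)=\chi L_\sigma U+2\sigma\nabla\chi\cdot\nabla U+UL_\sigma\chi$. By (5),
$$|L_\sigma(\chi U)|\le R^2M|\chi U|+C(1+M)\big(a\mathbf 1_{\{0\le x\le1\}}+b\mathbf 1_{\{9\le x\le10\}}\big).$$
Apply Proposition 6 to $\chi U$, with $\sigma$ extended independently of $x$ beyond $x=10$. The bound on $M$ lets us absorb the first term, so
$$\|e^\psi\chi U\|_{L^\infty}\le Ca\max_{0\le x\le1}e^\psi+Cb\max_{9\le x\le10}e^\psi .$$

By (6), the oscillation of $\psi$ on $Z$ is at most $C\tau$. By (11), its values on $\{2\le x\le3\}$ exceed those on $\{9\le x\le10\}$ by at least $(6-\pi)\tau-1$. Hence
$$\sup_{D(w,2r)}|U|\le e^{C'\tau}a+e^{-\tau}b .$$
Since $\tau/\omega(1/\tau)$ increases with $\tau$, this also holds with $\tau$ replaced by any $\tau'\ge\tau$. Take $\tau'=\tau+\log(b/a)/(C'+1)$, or let $\tau'\to\infty$ if $a=0$. ∎

### 4.4. Proof of $(E_\omega)$

Let $U$ satisfy the hypothesis of $(E_\omega)$, and put $W=(U,\kappa)$. Then $|LW|\le M|W|$ with $M=\sqrt2\,\tau/(C_0\omega(1/\tau))$. We first reduce this inequality locally to the setting of Proposition 7. A $C^1$ change of variables $\Psi$ replaces $A$ by $(D\Psi\,A\,D\Psi^{\mathsf T}/|\det D\Psi|)\circ\Psi^{-1}$, and $M$ by $CM$.

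**Reflection at the boundary.** Flatten the boundary smoothly, so that $\Omega$ is locally $\{x_2>0\}$. Put $\beta(x_1)=(A_{12}/A_{22})(x_1,0)$ and
$$\Psi(x)=\Big(x_1-\int_{x_1}^{x_1+x_2}\beta(s)\,ds,\ x_2\Big).$$
This is a local $C^1$ diffeomorphism whose derivative has modulus $C\omega$. On $\{x_2=0\}$ we have $\nabla\Psi_1=(1,-\beta)$, so the transformed matrix has $A_{12}=0$ there.

Extend $A_{11},A_{22}$ evenly, extend $A_{12}$ and $U$ oddly, and keep $\kappa$ constant. The extended matrix has modulus $C\omega$, and $|LW|\le CM|W|$ holds in a full neighbourhood of the boundary point.

**Isothermal coordinates.** Work near an interior or reflected point, taken as the origin, and put $\hat A=A/\sqrt{\det A}$. Solve $\operatorname{div}(\hat A\nabla h)=0$ in $D(0,r)$ with boundary values $x_1$. Apply the energy estimate and (4) to $h-x_1$, with $g$ the first column of $\hat A(0)-\hat A$. This gives $|\nabla(h-x_1)(0)|\le C\omega_*(r)$, so $\nabla h(0)\ne0$ for small $r$.

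Define $\tilde h$ by letting $\nabla\tilde h$ be the rotation of $\hat A\nabla h$ by $\pi/2$. Then $\Psi=(h,\tilde h)$ is a local $C^1$ diffeomorphism, and $D\Psi\,\hat A\,D\Psi^{\mathsf T}=(\det D\Psi)I$. It transforms $A$ into $\sigma I$, where $\sigma=\sqrt{\det A}\circ\Psi^{-1}$ has modulus $C\omega$.

Thus each $z\in\overline\Omega$ has a continuous open map $\pi_z:D(0,1)\to\overline\Omega$, independent of $W$, with $\pi_z(0)=z$. The function $|W|\circ\pi_z$ is the norm of a map satisfying the differential inequality of Proposition 7, with $CM$ in place of $M$.

**Propagation of smallness.** Fix a disc $\mathcal O'\Subset\mathcal O$, and put $a=\sup_{\mathcal O'}|W|$ and $b=\sup_\Omega|W|$. Call a relatively open set $\mathcal G\subset\overline\Omega$ *controlled* if, for all sufficiently large $C_0$,
$$\sup_{\mathcal G}|W|\le e^{C\tau}a^\vartheta b^{1-\vartheta},$$
with $C$ and $\vartheta>0$ independent of $W,N,\tau,C_0$.

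If $\mathcal G_z=\pi_z(D(0,1/2))$ meets a controlled set, then it is controlled. This follows by applying Proposition 7 along finitely many chains of small discs in $D(0,1)$. Finitely many sets $\mathcal G_z$ cover the connected compact set $\overline\Omega$, and $\mathcal O'$ is controlled. So $\overline\Omega$ is controlled, which gives $b\le e^{C\tau}a$.

Finally, (5) gives $|\nabla W|\le C\tau^2b\le e^{C\tau}a$ near $\overline{\mathcal O'}$. Hence $|W|\ge a/2$ on a disc of radius $e^{-C\tau}$ inside $\mathcal O$, and $b\le e^{C\tau}\|W\|_{L^2(\mathcal O)}$. This proves $(E_\omega)$ for large $C_0$.

Proposition 4 now gives (2). For $A\in C^\alpha$, take $\omega(r)=Cr^{\min(\alpha,1/2)}$. Theorem 2 is proved. ∎

## 5. Proof of Theorem 3

We construct a real quasimode supported away from $\mathcal O$, with error $e^{-c\lambda^{2/3}}$. The construction alternates between two directions, as in Pliś [20], and modulates phases, as in Meshkov [18]. See [10, 13] for related work on real solutions, and [8] for the use of Meshkov's example in control theory.

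We work on $\mathbb T^2\times\mathbb R$ with coordinates $(x_0,x_1,y)$, and write $x_j$ for $x_{j\bmod2}$. Let $\lambda=\Gamma\mu$, where $\Gamma$ is a large constant and $\mu\ge\mu_0(\Gamma)$. In Steps 1 and 2, constants are independent of $\Gamma$ and $\mu$.

**Step 1: an approximate solution.** Fix smooth functions as follows.

* $\beta\ge0$ is supported in $[-\frac14,\frac54]$, equals $1$ on $[\frac14,\frac34]$, and satisfies $\sum_j\beta(s-j)=1$.
* $b\ge0$ is even, nonincreasing in $|s|$, supported in $(-1,1)$, and equals $e^{-|s|}$ for $\frac14\le|s|\le\frac34$.
* $\zeta(s)=\pm1$ for $\pm s\ge\frac14$.
* $\varpi$ is $\pi$-periodic, and $\varpi(\xi)=\xi$ for $|\xi|\le\frac12$.

Define
$$k(s)=\sum_{j\in\mathbb Z}\operatorname{sgn}(j)\sqrt{\mu|j|}\;\beta(s-j),\qquad h(s)=\sum_{j\in\mathbb Z}\sqrt{\frac{1+|j|}\mu}\;\beta(s-j).$$
Relate $s$ to $y$ by $y=\int_0^sh$, and put $\Phi=\int_0^skh$. Then $\partial_y=h^{-1}\partial_s$ and $\partial_y\Phi=k$. For large $|s|$,
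$$|y|\asymp\mu^{-1/2}|s|^{3/2},\qquad\Phi\asymp s^2\asymp\mu^{2/3}|y|^{4/3}. \tag{13}$$
We only use the region $|y|\le1$.

Put $n=(\lambda+k^2)^{1/2}$ and $\nu_j=\big(\lambda+(k+\zeta(s-j)/h)^2\big)^{1/2}$. Let $n_j$ be an integer nearest to $\nu_j(j)$. Define
$$\Theta_j=n_jx_j+\Big(\frac{\nu_j}{n_j}-1\Big)\varpi(n_jx_j),\qquad v=e^{-\Phi}\sum_jb(s-j)\cos\Theta_j,\qquad r=(\Delta+\lambda)v .$$

On $|s-j|\le1$ we have $|k|\le C\sqrt{\mu(1+|j|)}$. There, $\partial_sk$, $1/h$ and all their $s$-derivatives are $O\big(\sqrt{\mu/(1+|j|)}\big)$. Also $\sqrt{\Gamma\mu}\le n\le\mu$. It follows that, together with all $s$-derivatives,
$$n_j^2-n^2=O(\mu),\qquad\nu_j/n_j-1=O(\mu/n^2)=O(1/\Gamma).$$

Consequently, applying $\Delta+\lambda$ to the $j$th term of $v$ multiplies it by $k^2+\lambda-n_j^2=O(\mu)$, up to an error $O(\mu e^{-\Phi})$. Each further derivative costs a factor $O(n)$. Thus
$$|\partial^\alpha v|\le C_\alpha n^{|\alpha|}e^{-\Phi},\qquad|\partial^\alpha r|\le C_\alpha\,\mu\,n^{|\alpha|}e^{-\Phi}. \tag{14}$$

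We claim that
$$|\nabla v|+n|v|\ge c\,ne^{-\Phi}\qquad\text{on }\operatorname{supp}r. \tag{15}$$
For $j\le s\le j+1$ only the terms $j$ and $j+1$ occur, and they depend on different angles. With $b_i=b(s-i)$, we therefore have
$$e^\Phi(|v|+|\nabla v|/n)\ge c\big(|b_j\cos\Theta_j+b_{j+1}\cos\Theta_{j+1}|+b_j|\sin\Theta_j|+b_{j+1}|\sin\Theta_{j+1}|\big).$$
The bracket is at least $|b_j-b_{j+1}|$. This proves (15) outside the window $j+\frac14<s<j+\frac34$.

Inside the window, both $b_j$ and $b_{j+1}$ are at least $e^{-3/4}$. So the lower bound holds if $n_jx_j$ or $n_{j+1}x_{j+1}$ is at distance at least $\frac12$ from $\pi\mathbb Z$.

In the remaining case, $k$ and $h$ are constant, and each of the two terms has the local form
$$\text{const}\cdot e^{-(k\pm1/h)y}\cos\big(\nu_i(x_i-\text{const})\big),\qquad\nu_i^2=\lambda+(k\pm1/h)^2 .$$
These are exact solutions, so $r$ vanishes near the point. This proves (15).

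**Step 2: an exact solution.** Put
$$g=\frac{r}{2(|\nabla v|^2+n^2v^2)}$$
on $\operatorname{supp}r$, and $g=0$ elsewhere. By (14) and (15), $g$ is smooth and $|\partial^\alpha g|\le C_\alpha\,\mu\,n^{|\alpha|-2}e^\Phi$.

Let $\tilde v=v-gv^2$. A direct computation gives
$$(\Delta+\lambda)\tilde v=v\,\big(2gn^2v-2g\Delta v-4\nabla g\cdot\nabla v-v\Delta g-\lambda gv\big).$$
The bracket is $O(\mu)$, and $gv=O(1/\Gamma)$. Fix $\Gamma$ large. Then $(\Delta+\lambda)\tilde v=\mathcal V\tilde v$ with $|\mathcal V|\le C\mu\le\lambda/2$. Equivalently,
$$\Delta\tilde v+\lambda\tilde\rho\,\tilde v=0,\qquad\tilde\rho=1-\mathcal V/\lambda\in[\tfrac12,\tfrac32].$$

Let $w=\chi(y)\tilde v$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. The region $|s|\le\frac14$ gives $\|w\|_{L^2}\ge c\mu^{-1/4}$. By (13) and (14),
$$\|(\Delta+\lambda\tilde\rho)w\|_{L^2}\le e^{-c\lambda^{2/3}}\|w\|_{L^2}.$$

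**Step 3: the lower bound.** Regard $w$ as a function on $\mathbb T^{d-1}\times[-1,1]$, independent of the additional angles. Embed this shell smoothly in $\Omega\setminus\overline{\mathcal O}$, and extend its flat metric to a smooth metric $\mathfrak g$ on $\overline\Omega$.

Take $A=\sqrt{\det\mathfrak g}\;\mathfrak g^{-1}$. Take $\rho=\sqrt{\det\mathfrak g}\;\tilde\rho$, with $\tilde\rho=1$ off the shell. Neither $A$ nor the bounds on $\rho$ depend on $\lambda$. After normalisation,
$$\|w\|=1,\qquad w|_{\mathcal O}=0,\qquad\|(\mathcal L-\lambda)w\|\le\epsilon:=e^{-c_1\lambda^{2/3}}.$$

Duhamel's formula gives $\|e^{-t\mathcal L}w-e^{-\lambda t}w\|\le\epsilon$ for $t\le1$. Hence $K(T)\ge e^{-\lambda T}/\epsilon-1$. Choosing $\lambda=(c_1/2T)^3$ gives $K(T)\ge\exp(c/T^2)$ for small $T$.

To obtain a single density, place translates of the construction in disjoint sub-shells of widths $\ell_i=2^{-i}$, with cutoffs at scale $\ell_i$. Choose $\lambda_i\to\infty$ so fast that $\ell_i=\lambda_i^{-o(1)}$. By (13), the errors are $\epsilon_i=\exp(-\lambda_i^{2/3-o(1)})$. Define $T_i$ by $e^{-\lambda_iT_i}=\sqrt{\epsilon_i}$. Then $T_i\to0$ and $\log K(T_i)\ge T_i^{-2+o(1)}$. The matching upper bound is Theorem 1. ∎
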